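\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{prop}[para]{Proposition}
\newtheorem{cor}[para]{Corollary}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tZ}{\tilde{Z}}
\newcommand{\tB}{\tilde{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Subrepresentations of Banach principal series]{On the closed subrepresentations of $p$-adic Banach principal series}
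\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group. We first localize the subquotients of a Banach principal series of $G$ on the flag variety, by studying their canonical dimension over arbitrarily small congruence subgroups. We then determine all closed subrepresentations of every principal series induced from an absolutely irreducible finite-dimensional representation. The length is $2^s$, where $s$ counts the simple roots whose rank one principal series has a nonzero finite-dimensional subrepresentation. This proves Schneider's irreducibility conjecture in a sharp form, with no restriction on $G$, on $p$ or on the inducing character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F/\Qp$ be a finite extension and let $G$ be the group of $F$-points of a connected reductive group over $F$. Admissible representations of $G$ on $p$-adic Banach spaces were introduced by Schneider--Teitelbaum (\cite{ST1}) and are now basic objects of the $p$-adic Langlands programme. The first examples are the principal series. One takes a minimal parabolic subgroup $B=ZU$ and an absolutely irreducible finite-dimensional continuous representation $\sigma$ of $Z$ over a finite extension $E$ of $\Qp$, and forms
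\[
\Pi=\Ind_B^G\sigma=\{f:G\to\sigma\text{ continuous}\ :\ f(gb)=\sigma(b)^{-1}f(g)\}.
\]
It is natural to ask when $\Pi$ is topologically irreducible and, if it is not, how it decomposes. For split simply connected groups Schneider conjectured that $\Pi$ is irreducible whenever the character $\sigma$ satisfies an anti-dominance condition with respect to all positive roots (\cite{Schneider}, Conj.~2.5).

\medskip

The case of $\mathrm{GL}_2(\Qp)$ goes back to \cite{ST1} and \cite{Schneider}, and Ban--Hundley proved irreducibility for characters in a certain cone (\cite{BH}). The strongest results known to us are due to Abe--Herzig. They found the optimal irreducibility criterion for unitary $\sigma$ (\cite{AH1}) and for $\mathrm{GL}_n(F)$ with $n\leq 3$ (\cite{AH2}). For general $n$, and under slightly stronger conditions for other split groups, they proved a variant of Schneider's conjecture (\cite{AH1}). They use the functors of Orlik--Strauch (\cite{OS}) to reduce to smooth $\sigma$, and their sufficient conditions involve the reducibility points of smooth principal series. We will see that these points play no role in the answer.

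\medskip

Let $\Delta$ be the set of simple roots and let $P_I$ be the standard parabolic subgroup attached to $I\subseteq\Delta$. In the first part of the paper we prove a localization theorem (Thm.~\ref{thm-loc}). It says that every closed subrepresentation of $\Pi$ is, up to finite codimension, a sum of representations induced from proper subgroups $P_I$.

In the second part we deduce the complete structure of $\Pi$. Let $\tau_I$ be the sum of the finite-dimensional subrepresentations of $\Ind_B^{P_I}\sigma$, and put
\[
\Pi_I:=\Ind_{P_I}^G\tau_I\subseteq\Pi,\qquad I(\sigma):=\{\alpha\in\Delta:\tau_{\{\alpha\}}\neq0\}.
\]
Our main result (Thm.~\ref{thm-main}) is that the closed subrepresentations of $\Pi$ are exactly the sums of the $\Pi_I$ with $I\subseteq I(\sigma)$. The length of $\Pi$ is $2^{|I(\sigma)|}$, and its irreducible constituents are
\[
v_I:=\Pi_I\Big/\sum_{J\supsetneq I}\Pi_J,\qquad I\subseteq I(\sigma).
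\]
In particular, $\Pi$ is irreducible if and only if $I(\sigma)$ is empty. If $G$ is split and $\sigma=\chi$ is a character, then $\alpha\in I(\chi)$ if and only if
\[
\chi(\alpha^\vee(t))=\prod_{\kappa:F\hookrightarrow\overline{E}}\kappa(t)^{-m_\kappa}\qquad(t\in F^\times)
\]
for some integers $m_\kappa\geq0$. So only the simple roots matter in Schneider's conjecture, and for these his condition is necessary as well as sufficient, once all embeddings of $F$ are taken into account. The answer has the same shape as the one modulo $p$ (\cite{AHHV}), although $\Pi$ need not have an invariant lattice. We do not treat infinite-dimensional inducing representations.

\medskip

The starting point of the proof is an idea of Schmidt (\cite{Schmidt}), who built on Ardakov--Wadsley (\cite{AW}): a module over the distribution algebra of a uniform group $H$ should be studied over the subgroups $H^{p^m}$. The large algebra is a crossed product over the small one, so the canonical dimension does not change. The small algebra has a polynomial graded ring, and dimension zero means finite dimension over $E$. Schmidt uses this descent to localize representations on the flag scheme and to bound their dimension. We use it, for Iwasawa algebras, to localize on the compact space $X=G/B$.

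Let $N$ be the dual of an infinite-dimensional subquotient of $\Pi$, and let $\delta$ be its canonical dimension. To each $\delta$-dimensional subquotient $A$ of $N$, over an arbitrarily small subgroup, we attach a subset of $X$. It consists of the points $x$ such that part of $A$ occurs in the measures concentrated near $x$. Characteristic varieties show that this support can be a proper subset. A contracting element of the split torus, together with the noetherian property, shows that only finitely many minimal limits of supports pass through a given point. These limits are then stable under unipotent radicals, which forces them to be fibres of a projection $G/B\to G/P_I$ with $I\neq\Delta$. Functions supported near such a fibre generate induced representations.

This last step (Lemma~\ref{lem-cut}) adapts an argument of Vign\'eras for representations modulo $p$ (\cite{Vig}). The strategy of looking for functions supported in a big cell also appears in \cite{AH1}. The finite-dimensional error term is removed by the classical translation principle.

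\section{Preliminaries on Iwasawa modules}

\begin{para}
Let $\cO$ be the ring of integers of $E$, with uniformizer $\varpi$ and residue field $k$. We regard $G$ as a Lie group over $\Qp$, and dimensions of groups and homogeneous spaces are taken over $\Qp$. The letter $H$, with or without decorations, denotes a compact open subgroup of $G$. The ring $\Lambda(H):=E\otimes_\cO\cO[[H]]$ is noetherian. The continuous dual $(\cdot)^*$ is an anti-equivalence from admissible Banach representations of $H$ to finitely generated $\Lambda(H)$-modules (\cite{ST1}, Thm.~3.5). Hence the admissible Banach representations of $G$ form an abelian category. The words subrepresentation, subquotient and irreducible will refer to this category. In particular subrepresentations are closed, and so are their finite sums.

A \emph{module over $H$} is a finitely generated $\Lambda(H)$-module $A$. We freely restrict it to open subgroups of $H$. For $g\in G$, transport of structure gives a module ${}^gA$ over $gHg^{-1}$. We have ${}^gA\cong A$ if $g\in H$, and for all $g$ if $A$ is the dual of an admissible representation of $G$.
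\end{para}

\begin{para}\label{para-dim}
The \emph{canonical dimension} of a module $A\neq0$ over $H$ is
\[
d(A):=\dim H-\min\{j:\mathrm{Ext}^j_{\Lambda(H)}(A,\Lambda(H))\neq0\},
\]
and $d(0):=-\infty$. For an admissible representation we take the dimension of its dual. We use the following standard facts (\cite{AW}, \S\S3 and 10; compare \cite{Schmidt}, \S9).
\begin{itemize}
\item[(D1)] The number $d(A)$ is unchanged by restriction to an open subgroup and by $A\mapsto{}^gA$. For a submodule $A'$ we have $d(A)=\max(d(A'),d(A/A'))$.
\item[(D2)] We have $d(A)\leq0$ if and only if $\dim_EA<\infty$.
\item[(D3)] If $A\neq0$, the number of factors of dimension $d(A)$ in a finite filtration of $A$ is bounded in terms of $A$.
\end{itemize}
Suppose that $H$ is uniform. The graded ring of $k[[H]]$ for the powers of the maximal ideal is the symmetric algebra of $k\otimes_{\mathbb{F}_p}H/H^p$ (\cite{DDMS}, Thm.~7.24). Choose a finitely generated $\cO[[H]]$-lattice $A^\circ\subset A$. The support of $\mathrm{gr}(A^\circ/\varpi A^\circ)$ is the \emph{characteristic variety} $\Ch(A)$.
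\begin{itemize}
\item[(D4)] The variety $\Ch(A)$ is independent of $A^\circ$ and has dimension $d(A)$. For a submodule $A'$ we have $\Ch(A)=\Ch(A')\cup\Ch(A/A')$.
\end{itemize}
\end{para}

\begin{para}
Fix an integer $\delta\geq1$. Let $A$ be a module over $H$, of any dimension. A \emph{piece} of $A$ is a module of dimension $\delta$, over some open subgroup $H'\subseteq H$, which is isomorphic to a subquotient of $A$ over $H'$. A piece of a piece is a piece, and a piece remains one when $H'$ is made smaller. Two modules are \emph{linked} if they have a common piece.

A module $T$ over $H$ is \emph{critical} if $d(T)=\delta$ and all its proper quotients over $H$ have dimension less than $\delta$. A module $A$ of dimension $\delta$ has a critical quotient, by the noetherian property. By (D3) it therefore has a finite filtration whose bottom term has dimension less than $\delta$ and whose other factors are critical.
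\end{para}

\begin{lemma}\label{lem-piece}
Suppose that $A$ has a finite filtration with factors $A_i$, or is a finite sum of submodules $A_i$. Then every piece $C$ of $A$ is linked to some $A_i$. If $A$, $C$ and the $A_i$ are all taken over $H$, the common piece can be taken over $H$.
\end{lemma}

\begin{proof}
A finite sum is a quotient of the direct sum, so it suffices to treat filtrations. The induced filtration of $C$ has factors which are subquotients of the $A_i$. One of them has dimension $\delta$ by (D1).
\end{proof}

\begin{lemma}\label{lem-crit}
Let $T$ be critical over $H$ and let $H'\subseteq H$ be open and normal. Every nonzero submodule of $T$ over $H'$ has dimension $\delta$. Every piece of $T$ over $H'$ has a piece which is isomorphic to a submodule of $T$ over $H'$.
\end{lemma}

\begin{proof}
Let $A\subseteq T$ be a nonzero submodule over $H'$. The finite sum $\sum_{h\in H/H'}hA$ is a nonzero submodule over $H$, so the quotient of $T$ by it has dimension less than $\delta$. Hence $d(A)=\delta$. It follows that $T$ has a critical submodule over $H'$, and we now take $A$ to be one. By Lemma~\ref{lem-piece} a piece of $T$ over $H'$ has a piece which is a subquotient of some $hA$ over $H'$. Since $hA$ is critical, its subquotients of dimension $\delta$ are submodules.
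\end{proof}

\section{Banach principal series}

\begin{para}
Let $S\subseteq Z$ be the maximal split torus and let $\bar B=Z\bar U$ be opposite to $B$. For $I\subseteq\Delta$ write $P_I=L_IN_I$ with $L_I\supseteq Z$, and let $\bar N_I$ be opposite to $N_I$. We inflate $\sigma$ to $B$ and let $G$ act on $\Pi=\Ind_B^G\sigma$ by left translation. Put
\[
\rho_I:=\Ind_B^{P_I}\sigma=\Ind_{B\cap L_I}^{L_I}\sigma .
\]
Then $\Pi=\Ind_{P_I}^G\rho_I$. The functor $\Ind_{P_I}^G$ is exact, because $G\to G/P_I$ has a continuous section.

The flag variety $X:=G/B$ is a profinite space. Let $x_0$ and $x_1$ be the points with stabilizers $B$ and $\bar B$. For a compact open subset $\Omega\subseteq X$ let $\Pi(\Omega)$ be the space of functions in $\Pi$ supported over $\Omega$, and let $M(\Omega):=\Pi(\Omega)^*$. We abbreviate
\[
M:=M(X),\qquad M_x(H):=M(Hx).
\]
If $\Omega$ is stable under $H$, then $M(\Omega)$ is the direct sum of the $M_x(H)$ over the finitely many $H$-orbits in $\Omega$. We have ${}^gM_x(H)\cong M_{gx}(gHg^{-1})$ and $M_{x_0}(H)=\Lambda(H)\otimes_{\Lambda(H\cap B)}\sigma^*$. In particular $\Pi$ is admissible.
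\end{para}

\begin{para}
Choose a $\mathbb{Z}_p$-lattice $\frh\subset\mathrm{Lie}(G)$ which is the sum of its intersections with the weight spaces of $S$. We take it so small that $[\frh,\frh]\subseteq p^2\frh$ and that the exponential map identifies it with a uniform open subgroup $H_0$. Put
\[
H_m:=H_0^{p^m}=\exp(p^m\frh).
\]
These subgroups are normal in $H_0$, and $H_0$ acts trivially on $H_m/H_{m+1}$.

Let $P$ be one of the $P_I$ or its opposite, and let $\bar N$ be the unipotent radical of the opposite of $P$. Then $H_m=(H_m\cap\bar N)(H_m\cap P)$, and ordered bases of the two factors together form an ordered basis of $H_m$. Let $\Sigma_P$ be the linear subspace of $\mathrm{Spec}\,\mathrm{gr}\,k[[H_m]]$ on which the image of $H_m\cap P$ in $H_m/H_{m+1}$ vanishes. Note that $\dim\Sigma_P=\dim G/P$ and $\Sigma_B\cap\Sigma_{\bar B}=\{0\}$.
\end{para}

\begin{lemma}\label{lem-ch}
Let $\tau\neq0$ be a finite-dimensional continuous representation of $P$. The module $A=\Lambda(H_m)\otimes_{\Lambda(H_m\cap P)}\tau^*$ is finite free over $\Lambda(H_m\cap\bar N)$, and $\Ch(A)=\Sigma_P$ for large $m$. Moreover $d(\Ind_P^G\tau)=\dim G/P$.
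\end{lemma}

\begin{proof}
Freeness follows from the product decomposition of $H_m$. For large $m$ the group $H_m\cap P$ preserves a lattice in $\tau^*$ and acts trivially on its reduction. The reduction of the induced lattice in $A$ is then a sum of copies of $k[[H_m]]\otimes_{k[[H_m\cap P]]}k$. The expansion of elements of $k[[H_m]]$ in ordered monomials shows that the graded module of the latter is the coordinate ring of $\Sigma_P$. Finally, over a small enough subgroup the dual of $\Ind_P^G\tau$ is a finite sum of conjugates of such modules $A$, restricted to that subgroup. Now use (D1) and (D4).
\end{proof}

\begin{cor}\label{cor-opp}
The modules $M_{x_0}(H_0)$ and $M_{x_1}(H_0)$ are not linked, whatever the value of $\delta\geq1$.
\end{cor}

\begin{proof}
Let $C$ be a common subquotient over $H_m$, with $m$ large. Over $H_m$ the module $M_{x_0}(H_0)$ is a direct sum of modules ${}^hM_{x_0}(H_m)$ with $h\in H_0$. Each of them has characteristic variety $\Sigma_B$, since $h$ acts trivially on $H_m/H_{m+1}$. The same holds at $x_1$ with $\bar B$. So $\Ch(C)\subseteq\{0\}$ and $d(C)\leq0$.
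\end{proof}

\begin{para}
Let $I\subseteq\Delta$. Restriction to $\bar N_I$ identifies the functions in $\Ind_{P_I}^G\rho_I$ having compact support in the big cell $\bar N_IP_I/P_I$ with $C_c(\bar N_I,\rho_I)$. For a subrepresentation $\Pi'\subseteq\Pi$ put
\[
\rho_I(\Pi'):=\{v\in\rho_I:\ C_c^\infty(\bar N_I,E)\otimes v\subseteq\Pi'\}.
\]
This is a closed subspace, and it is $L_I$-stable because $L_I$ normalizes $\bar N_I$. As $\Pi'$ is closed, it contains $C_c(\bar N_I,\rho_I(\Pi'))$. The space $G/P_I$ has a finite partition into compact open subsets of translates of the big cell. Therefore
\[
\Ind_{P_I}^G\rho_I(\Pi')\subseteq\Pi'.
\]
We put $\bar N_{I,0}:=H_0\cap\bar N_I$ and $\Omega_I:=\bar N_{I,0}P_I/B$. This is a compact open neighbourhood of $P_I/B$ in $X$.
\end{para}

\begin{lemma}\label{lem-cut}
We have $\Pi'\cap\Pi(\Omega_I)\subseteq\Ind_{P_I}^G\rho_I(\Pi')$.
\end{lemma}

\begin{proof}
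Write $\bar N_0=\bar N_{I,0}$ and $\rho=\rho_I$. The space $\cV:=\Pi'\cap\Pi(\Omega_I)$ is a closed subspace of $C(\bar N_0,\rho)$ which is stable under translation by $\bar N_0$. Choose $z\in S$ central in $L_I$ such that the groups $z^n\bar N_0z^{-n}$, $n\geq0$, decrease to $\{1\}$. By Schur's lemma $z$ acts on $\sigma$, hence on $\rho$, by a scalar. So $\cV$ is stable under the operator $\varphi$ which sends $f$ to the function $u\mapsto f(z^{-1}uz)$ on $z\bar N_0z^{-1}$, extended by zero.

Let $\rho^\circ\subset\rho$ be a bounded open lattice. For $j\geq1$ put $R_j=\rho^\circ/\varpi^j\rho^\circ$, and let $\cV_j$ be the image of $\cV\cap C(\bar N_0,\rho^\circ)$ in $C^\infty(\bar N_0,R_j)$. Let $R'_j\subseteq R_j$ consist of the values of the constant functions in $\cV_j$. Applying powers of $\varphi$ and translations, we get $C^\infty(\bar N_0,R'_j)\subseteq\cV_j$.

We claim that equality holds. The quotient embeds in $C^\infty(\bar N_0,R_j/R'_j)$. It is a smooth representation of a pro-$p$ group on a module killed by a power of $p$. If it were nonzero, it would contain a nonzero invariant, that is, a constant function with value $a+R'_j$ for some $a\notin R'_j$. But then the constant function $a$ would lie in $\cV_j$. This contradiction proves the claim.

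Now let $f\in\cV\cap C(\bar N_0,\rho^\circ)$, let $u\in\bar N_0$ and let $\phi\in C^\infty(\bar N_0,\cO)$. By the claim, $\phi\otimes f(u)$ reduces into $\cV_j$ for every $j$. So it lies in the closed space $\cV$. Translating by $\bar N_I$ gives $f(u)\in\rho_I(\Pi')$, as required.
\end{proof}

\section{Localization on the flag variety}

In this section, up to Prop.~\ref{prop-fibre}, $N$ is the dual of an infinite-dimensional subquotient of the $G$-representation $\Pi$. Pieces and links refer to $\delta:=d(N)$, which is at least $1$ by (D2). Note that the pieces of $N$ are permuted by $G$.

\begin{para}
The \emph{support} of a module $A$ over $H$ is
\[
\Supp A:=\{x\in X:\ A\text{ is linked to }M_x(H)\}.
\]
It is a union of $H$-orbits, hence compact and open. It does not change when $H$ is replaced by an open subgroup $H'$. To see this we may assume that $H'$ is normal. Then $M_x(H)$ is a direct sum of modules ${}^hM_x(H')$ with $h\in H$, and ${}^hA\cong A$, so Lemma~\ref{lem-piece} applies.

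It follows that $\Supp{}^gA=g\Supp A$, and that $\Supp C\subseteq\Supp A$ for every piece $C$ of $A$. Since $N$ is a subquotient of $M$, Lemma~\ref{lem-piece} shows that every piece of $N$ has nonempty support.
\end{para}

\begin{lemma}\label{lem-proper}
There is a piece of $N$ whose support is different from $X$.
\end{lemma}

\begin{proof}
Since $\Supp N$ is nonempty and $G$-stable, it contains $x_0$. So $N$ and $M_{x_0}(H_0)$ have a common piece. By Cor.~\ref{cor-opp} its support does not contain $x_1$.
\end{proof}

The following finiteness statement is the main point of the paper.

\begin{prop}\label{prop-bound}
There is an integer $\ell$ with the following property. If $A_1,\dots,A_s$ are pairwise unlinked pieces of $N$ whose supports contain $x_0$, then $s\leq\ell$.
\end{prop}

\begin{proof}
Put $\bar U_0:=H_0\cap\bar U$ and $M_0:=M_{x_0}(H_0)$. By Lemma~\ref{lem-ch} the module $M_0$ is finitely generated over $\Lambda(\bar U_0)$. Fix a filtration of $N$ over $H_0$ whose factors are critical or of dimension less than $\delta$. Let $T_1,\dots,T_r$ be those critical factors which are linked to $M_0$.

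We first define $\ell$. Fix $a\in\{1,\dots,r\}$. By Lemma~\ref{lem-crit} there are an open normal subgroup $H'\subseteq H_0$ and a nonzero submodule $C\subseteq T_a$ over $H'$ which is a piece of $M_0$. For $h\in H_0$ the submodule $hC$ is a piece of ${}^hM_0\cong M_0$, so it is finitely generated over $\Lambda(\bar U_0\cap H')$. Thus
\[
T'_a:=\sum_{h\in H_0/H'}hC
\]
is a nonzero submodule of $T_a$ over $H_0$ which is noetherian over $\Lambda(\bar U_0)$. It therefore has finite uniform dimension: there is an integer $\ell_a$ such that every direct sum of nonzero $\Lambda(\bar U_0)$-submodules of $T'_a$ has at most $\ell_a$ terms. Put $\ell:=\ell_1+\dots+\ell_r$.

Now let $A_1,\dots,A_s$ be as in the statement, all taken over one subgroup $H$. Choose $t\in S$ such that $t^n\bar U_0t^{-n}$ shrinks to $\{1\}$. Then $t^{-n}Ht^n$ contains $\bar U_0$ for large $n$. As $t$ fixes $x_0$, we may conjugate all the $A_i$ by $t^{-n}$. So we may assume that
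\[
\bar U_0\subseteq H\subseteq H_0 .
\]
Each $A_i$ is linked to $M_{x_0}(H)\subseteq M_0$. Apply Lemmas~\ref{lem-piece} and \ref{lem-crit} to a common piece, viewed as a piece of $N$. We find an index $a(i)$ and a nonzero submodule $C_i\subseteq T_{a(i)}$ which is a piece of $A_i$. We may take all the $C_i$ over one open normal subgroup $H''$ of $H_0$ contained in $H$. Put
\[
D_i:=\sum_{u\in\bar U_0}uC_i\ \subseteq\ T_{a(i)}.
\]
This is a finite sum, and it is a module over $\bar U_0H''$. Each $uC_i$ is a piece of ${}^uA_i$, and ${}^uA_i\cong A_i$ because $u\in H$.

Fix $a$ and consider the indices $i$ with $a(i)=a$. The sum of the corresponding $D_i$ is direct. Otherwise some $D_i$ meets the sum of the others in a nonzero module, which has dimension $\delta$ by Lemma~\ref{lem-crit}. Two applications of Lemma~\ref{lem-piece} then give a common piece of $A_i$ and some $A_j$ with $j\neq i$, which is excluded. Moreover $D_i\cap T'_a\neq0$, since $d(T_a/T'_a)<\delta=d(D_i)$. Hence there are at most $\ell_a$ such indices.
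\end{proof}

\begin{para}
Call a subset of $X$ \emph{thin} if it contains the support of no piece of $N$. A \emph{carrier} is a closed subset of $X$ which has no thin neighbourhood. The empty set is not a carrier, the support of a piece of $N$ is a carrier, and $G$ permutes the carriers. By compactness, the intersection of a chain of carriers is a carrier. So every carrier contains a minimal one.
\end{para}

\begin{lemma}\label{lem-finite}
At most $\ell$ minimal carriers contain $x_0$.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_s$ be distinct minimal carriers through $x_0$. For $i\neq j$ the set $Y_i\cap Y_j$ is not a carrier, so it has a thin open neighbourhood. By compactness there are compact open neighbourhoods $\Omega^{(i)}$ of $Y_i$ such that $\Omega^{(i)}\cap\Omega^{(j)}$ is thin for all $i\neq j$. Choose $H$ stabilizing all of them.

The closed set $Y_i\setminus Hx_0$ is properly contained in $Y_i$, so it has a thin open neighbourhood $\Theta_i$. The set $\Omega^{(i)}\cap(\Theta_i\cup Hx_0)$ is a neighbourhood of $Y_i$. It therefore contains the support of a piece $A_i$ of $N$, and this support must meet $Hx_0$. After conjugating $A_i$ by an element of $H$ we have
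\[
x_0\in\Supp A_i\subseteq\Omega^{(i)}.
\]
A common piece of $A_i$ and $A_j$ would have its support in the thin set $\Omega^{(i)}\cap\Omega^{(j)}$. So the $A_i$ are pairwise unlinked, and $s\leq\ell$ by Prop.~\ref{prop-bound}.
\end{proof}

\begin{prop}\label{prop-fibre}
There is a proper subset $I\subsetneq\Delta$ such that $P_I/B$ is a carrier.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-proper} there is a minimal carrier $Y\neq X$. We may assume that $x_0\in Y$. The group $U$ permutes the finitely many minimal carriers through $x_0$. Being divisible, it has no proper subgroup of finite index, so it stabilizes each of them. By the Bruhat decomposition, $U$ and $B$ have the same orbits on $X$. Hence every minimal carrier through $x_0$ is stable under $B$.

The stabilizer of $Y$ in $G$ thus contains $B$ and equals $P_I$ for some $I$. If $gx_0\in Y$, then $g^{-1}Y$ is a minimal carrier through $x_0$, so $gBg^{-1}\subseteq P_I$. By a standard property of Tits systems this implies $g\in P_I$. Therefore $Y=P_I/B$, and $I\neq\Delta$ because $Y\neq X$.
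\end{proof}

\begin{thm}\label{thm-loc}
Let $\Pi'\subseteq\Pi$ be a subrepresentation. Then
\[
\Pi'_{\rm ind}:=\sum_{I\subsetneq\Delta}\Ind_{P_I}^G\rho_I(\Pi')
\]
has finite codimension in $\Pi'$.
\end{thm}

\begin{proof}
Suppose not, and apply the above to $N:=(\Pi'/\Pi'_{\rm ind})^*$. Let $I$ be as in Prop.~\ref{prop-fibre}. Then $N$ has a piece $A$ with $\Supp A\subseteq\Omega_I$. Take $A$ over a subgroup $H$ which stabilizes $\Omega_I$.

The kernel of the restriction map $\Pi'\to\Pi(X\setminus\Omega_I)$ lies in $\Pi'_{\rm ind}$ by Lemma~\ref{lem-cut}. By duality, $N$ is a subquotient of $M(X\setminus\Omega_I)$ over $H$. By Lemma~\ref{lem-piece}, $A$ is linked to $M_x(H)$ for some $x\notin\Omega_I$. This contradicts the choice of $A$.
\end{proof}

\section{Finite-dimensional subquotients}

\begin{para}
Recall that $\tau_I$ is the sum of the finite-dimensional subrepresentations of $\rho_I$, and that $I(\sigma)=\{\alpha:\tau_{\{\alpha\}}\neq0\}$. These objects are compatible with finite extensions of $E$. For the results of this section we may therefore enlarge $E$.

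Let $\tG$ be the group of $F$-points of the product of the isotropic almost simple factors of the simply connected cover of the derived group. Let $\tB$ and $\tZ$ be the preimages of $B$ and $Z$. The image of $\tG$ in $G$ is normal, and $\tG/\tB=X$. So $\Pi$ restricts to $\Ind_{\tB}^{\tG}\sigma$. The same construction for $L_{\{\alpha\}}$ gives a subgroup $\tG_\alpha\subseteq\tG$. We need two structural facts.
\begin{itemize}
\item[(G1)] The group $\tG$ is generated by the conjugates of the unipotent radical of $\tB$ (\cite{PR}, Thm.~7.6). Hence it has no proper open normal subgroup.
\item[(G2)] The group $\tZ$ is generated by the subgroups $\tZ\cap\tG_\alpha$, $\alpha\in\Delta$ (\cite{AHHV}, II.4).
\end{itemize}
\end{para}

\begin{para}
Restrict scalars from $F$ to $\Qp$ and then extend them to $E$. The group $\tG$ yields a simply connected semisimple group $\sG$ over $E$, which we may assume to be split. Its subgroups $\tB$, $\tZ$, $\tG_\alpha$ yield $\sZ\sU$, $\sZ$, $\sG_\alpha$. Choose a split maximal torus $\sT\subseteq\sZ$ and a Borel subgroup between $\sT$ and $\sZ\sU$. The simple roots of $\sG_\alpha$ are simple roots of $\sG$. Every simple root of $\sG$ arises in this way, because there is no anisotropic factor.

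Let $W_\mu$ be the irreducible algebraic representation of $\sZ$ of lowest weight $\mu$. If $\mu$ is antidominant for $\sG$, let $V_\mu$ be the irreducible representation of $\sG$ of lowest weight $\mu$. Its space of $\sU$-coinvariants is $W_\mu$. By Zariski density and Frobenius reciprocity,
\begin{equation}\label{eq-frob}
\Hom_{\tG}(V_\mu,\Pi)=\Hom_{\tZ}(W_\mu,\sigma).
\end{equation}

Every finite-dimensional continuous representation $\pi$ of $\tG$ is a direct sum of $V_\mu$'s. Indeed, its derivative integrates to an algebraic representation $\pi'$. The operators $\pi(g)\pi'(g)^{-1}$ commute with the Lie algebra, hence with $\pi'(\tG)$. So they define a homomorphism on $\tG$ with open kernel, which is trivial by (G1).

We call $\sigma$ \emph{integrable} for $G$ if its restriction to $\tZ$ is a direct sum of representations $W_\mu$ with $\mu$ antidominant for $\sG$.
\end{para}

\begin{lemma}\label{lem-tau}
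We have $\tau_I\neq0$ if and only if $\sigma$ is integrable for $L_I$, and this holds if and only if $I\subseteq I(\sigma)$. In this case $\tau_I$ is finite-dimensional and irreducible.
\end{lemma}

\begin{proof}
Replacing $G$ by $L_I$, we may assume that $I=\Delta$. If $\tau\subseteq\Pi$ is a nonzero finite-dimensional subrepresentation, evaluation at $1$ gives a surjection $\tau_U\to\sigma$. So $\sigma$ is integrable.

Conversely, let $\sigma$ be integrable. By \eqref{eq-frob} the space of $\tG$-finite vectors in $\Pi$ is
\[
\bigoplus_\mu V_\mu\otimes\Hom_{\tZ}(W_\mu,\sigma).
\]
It is finite-dimensional and $G$-stable, so it equals $\tau_\Delta$. Evaluation at $1$ identifies $(\tau_\Delta)_U$ with $\sigma$. A nonzero subrepresentation $\tau\subseteq\tau_\Delta$ surjects onto $\sigma$. Hence $(\tau_\Delta/\tau)_U=0$ and $\tau=\tau_\Delta$.

If $\tau_\Delta\neq0$, restriction of functions shows that $\tau_{\{\alpha\}}\neq0$ for all $\alpha$. Suppose conversely that all $\tau_{\{\alpha\}}$ are nonzero, so that $\sigma$ is integrable for each $L_{\{\alpha\}}$. Then every simple coroot of $\sG$ acts in the derivative of $\sigma$ semisimply and with integer eigenvalues. These coroots span the cocharacter lattice of $\sT$. So the derivative integrates to an algebraic representation $\sigma'$ of $\sZ$. On $\tZ\cap\tG_\alpha$ the representations $\sigma$ and $\sigma'$ are both algebraic and have the same derivative, so they agree. By (G2) they agree on $\tZ$. A lowest weight vector for $\sZ$ is also one for each $\sZ\cap\sG_\alpha$, so its weight is non-positive on every simple coroot. Thus $\sigma$ is integrable for $G$.
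\end{proof}

\begin{prop}\label{prop-fd}
If $I(\sigma)=\Delta$, then $\Pi/\tau_\Delta$ has no nonzero finite-dimensional subquotient.
\end{prop}

\begin{proof}
Restricting to $\tG$ and decomposing $\sigma$, we may assume that $G=\tG$ and $\sigma=W_\mu$ with $\mu$ antidominant. Then $\tau_\Delta=V_\mu$. We write $\Ind$ for $\Ind_B^G$. For an admissible representation $\Pi_1$ and an irreducible representation $V$, let $[\Pi_1:V]$ be the supremum of the number of factors isomorphic to $V$ in a finite filtration of $\Pi_1$. By Schreier's refinement theorem it is additive in short exact sequences.

We first show that $[\Ind\one:\one]\leq1$. The unit ball of $\Ind\one=C(X,E)$ is $G$-stable, with reduction $C^\infty(X,k)$. A filtration of $\Ind\one$ induces one of the reduction, and one-dimensional factors give one-dimensional factors. So it is enough to see that $C^\infty(X,k)$ has only one such factor as a $B$-representation. This is due to Vign\'eras (\cite{Vig}), and we recall the argument. The Bruhat decomposition gives a filtration with factors $C_c^\infty(U_w,k)$, where $U_w=U\cap w\bar Uw^{-1}$ and $w$ runs over the Weyl group. A nonzero $B$-stable subspace of such a factor contains a nonzero function supported in a compact open subgroup of $U_w$. This subgroup is pro-$p$, so the subspace contains its characteristic function. Using $S$ and translations, we see that it is the whole factor. Thus each factor is irreducible, and it is infinite-dimensional for $w\neq1$.

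Next let $\eta$ be half the sum of the positive roots of $\sG$. The centre of the enveloping algebra acts on the locally analytic vectors of $\Ind W_\nu$ by the character attached to the lowest weight $\nu$. Indeed, it does so after evaluation at $1$, and it commutes with $G$. The locally analytic vectors are dense in every subrepresentation (\cite{ST2}, Thm.~7.1). Hence
\begin{equation}\label{eq-link}
[\Ind W_\nu:V_\lambda]\neq0\quad\Longrightarrow\quad \eta-\nu=w(\eta-\lambda)
\end{equation}
for some element $w$ of the Weyl group of $\sG$. Taking $\nu=\mu$, we find that $V_\mu$ is the only possible irreducible finite-dimensional subquotient of $\Pi$. It remains to show that $[\Pi:V_\mu]\leq1$.

We have $\Pi\otimes V_\mu^*\cong\Ind(W_\mu\otimes V_\mu^*)$. Therefore
\[
[\Pi:V_\mu]\leq[\Pi\otimes V_\mu^*:\one]=\sum_\nu[\Ind W_\nu:\one],
\]
where $W_\nu$ runs over the composition factors of $W_\mu\otimes V_\mu^*$ under $\sZ\sU$, with multiplicities. Each $\nu$ is the sum of $\mu$ and a weight of $V_\mu^*$. So $\nu\leq0$ in the order defined by the positive roots. If the term belonging to $\nu$ is nonzero, then \eqref{eq-link} gives $\nu=\eta-w\eta\geq0$, whence $\nu=0$. The factor $W_0=\one$ occurs exactly once, because $W_\mu$ occurs exactly once in $V_\mu$. So the sum is at most $1$.
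\end{proof}

\section{The lattice of subrepresentations}

\begin{para}
The subrepresentation $\Pi_I=\Ind_{P_I}^G\tau_I$ consists of the $f\in\Pi$ such that every translate of $f$ restricts on $P_I$ to an element of $\tau_I$. We have $\Pi_\emptyset=\Pi$, and $\Pi_J\subseteq\Pi_I$ for $I\subseteq J$. By Lemma~\ref{lem-tau}, $\Pi_I\neq0$ if and only if $I\subseteq I(\sigma)$. A family $\cI$ of subsets of $I(\sigma)$ is an \emph{upper set} if $I\in\cI$ and $I\subseteq J\subseteq I(\sigma)$ imply $J\in\cI$.
\end{para}

\begin{thm}\label{thm-main}
Let $G$ be a connected reductive group over a finite extension of $\Qp$, and let $\sigma$ be an absolutely irreducible finite-dimensional continuous representation of $Z$ over $E$. The map
\[
\cI\longmapsto\sum_{I\in\cI}\Pi_I
\]
is an isomorphism of ordered sets from the upper sets of subsets of $I(\sigma)$ onto the closed subrepresentations of $\Ind_B^G\sigma$.
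\end{thm}

\begin{proof}
We prove surjectivity by induction on $|\Delta|$. If $\Delta=\emptyset$, then $\Pi=\sigma$ and there is nothing to show. Let $\Pi'\subseteq\Pi$ be a nonzero subrepresentation. The induction hypothesis applies to the subrepresentations $\rho_I(\Pi')\subseteq\rho_I$ for $I\neq\Delta$. By exactness and transitivity of induction, $\Pi'_{\rm ind}$ is a sum of representations $\Pi_I$ with $I\subseteq J:=I(\sigma)$. By Thm.~\ref{thm-loc} the quotient $\Pi'/\Pi'_{\rm ind}$ is finite-dimensional.

If $\Pi'_{\rm ind}=0$, then $\Pi'$ is finite-dimensional, and $\Pi'=\tau_\Delta=\Pi_\Delta$ by Lemma~\ref{lem-tau}. Otherwise $\Pi'_{\rm ind}=\Ind_{P_J}^G\rho'$ for a subrepresentation $\rho'\subseteq\rho_J$ which contains $\tau_J$. Then
\[
\Pi'/\Pi'_{\rm ind}\subseteq\Ind_{P_J}^G(\rho_J/\rho').
\]
Evaluation at $1$ maps the left-hand side onto a finite-dimensional subrepresentation of $\rho_J/\rho'$. This is zero by Prop.~\ref{prop-fd}, applied to $L_J$. A $G$-stable space of functions which all vanish at $1$ is zero, so $\Pi'=\Pi'_{\rm ind}$. In both cases $\Pi'$ is a sum of $\Pi_I$'s, and we may enlarge the index set to an upper set.

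It remains to show the following. If $\cI$ is an upper set and $I\subseteq I(\sigma)$ does not belong to $\cI$, then $\Pi_I$ is not contained in $\sum_{J\in\cI}\Pi_J$. Put $I^c=\Delta\setminus I$ and consider the restriction map $\Pi\to\rho_{I^c}$. Since $P_{I^c}\cap P_I=B$, the map $P_{I^c}/B\to G/P_I$ is a closed embedding of profinite spaces. Also $\tau_I$ surjects onto $\sigma$. Hence $\Pi_I$ maps onto $\rho_{I^c}$.

On the other hand, each $J\in\cI$ contains some $\alpha\in I^c$. So $\Pi_J$ maps into $\Ind_{P_{\{\alpha\}}}^{P_{I^c}}\tau_{\{\alpha\}}$. By Lemma~\ref{lem-ch} for $L_{I^c}$, this representation has smaller canonical dimension than $\rho_{I^c}$. By (D1), a finite sum of such subrepresentations is proper.
\end{proof}

\begin{cor}\label{cor-JH}
The representation $\Ind_B^G\sigma$ has length $2^{|I(\sigma)|}$. Its composition factors are the representations $v_I=\Pi_I/\sum_{J\supsetneq I}\Pi_J$ for $I\subseteq I(\sigma)$. They are absolutely irreducible, and $d(v_I)=\dim G/P_I$. The only irreducible subrepresentation is $\Pi_{I(\sigma)}$, and the only irreducible quotient is $v_\emptyset$. In particular, $\Ind_B^G\sigma$ is irreducible if and only if $I(\sigma)=\emptyset$.
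\end{cor}

\begin{proof}
A maximal chain of upper sets is obtained by adjoining the subsets of $I(\sigma)$ one at a time. The factor belonging to $I$ is a nonzero quotient of $v_I$. Now $v_I$ is irreducible, because the upper sets $\{J\supseteq I\}$ and $\{J\supsetneq I\}$ differ by one element. This remains true after any finite extension of $E$. There is a unique minimal nonempty upper set and a unique maximal proper one. The dimension formula follows from Lemma~\ref{lem-ch} and (D1).
\end{proof}

\begin{cor}
Let $\tau$ be an absolutely irreducible finite-dimensional continuous representation of $L_I$. Then $\Ind_{P_I}^G\tau$ is reducible if and only if, for some $\alpha\in\Delta\setminus I$, the representation $\Ind_{P_I}^{P_{I\cup\{\alpha\}}}\tau$ has a nonzero finite-dimensional subrepresentation.
\end{cor}

\begin{proof}
Such a subrepresentation is proper, and inducing it to $G$ shows reducibility. For the converse we may enlarge $E$, so that the nonzero space $\tau_{U\cap L_I}$ has an absolutely irreducible quotient $\sigma$. Then $\tau\cong\tau_I$ by Lemma~\ref{lem-tau}, and $\Ind_{P_I}^G\tau=\Pi_I$. If this is reducible, there is some $\alpha\in I(\sigma)\setminus I$. Then $\tau_{I\cup\{\alpha\}}$ is a subrepresentation of the required kind.
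\end{proof}

\begin{para}
Finally, let $G$ be split and let $\sigma=\chi$ be a continuous character of the torus $Z$. Call a character of $F^\times$ \emph{non-positive algebraic} if it equals $\prod_\kappa\kappa^{-m_\kappa}$ with integers $m_\kappa\geq0$, where $\kappa$ runs over the $\Qp$-embeddings of $F$ into $\overline E$. Here $\tG_\alpha=\mathrm{SL}_2(F)$, and its diagonal torus maps to $Z$ through $\alpha^\vee$. By Lemma~\ref{lem-tau}, $\alpha\in I(\chi)$ if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic.
\end{para}

\begin{cor}\label{cor-split}
For split $G$, the representation $\Ind_B^G\chi$ has length $2^s$, where $s$ is the number of simple roots $\alpha$ such that $\chi\circ\alpha^\vee$ is non-positive algebraic. In particular, the principal series $\Ind_B^G(\chi_1\otimes\dots\otimes\chi_n)$ of $\mathrm{GL}_n(F)$, with $B$ upper triangular, is irreducible if and only if none of the characters $\chi_i\chi_{i+1}^{-1}$ is non-positive algebraic. \qed
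\end{cor}

Remarks: (1) Let $F=\Qp$, let $G$ be split and simply connected, and let $\eta$ be half the sum of the positive roots. In our normalization, the hypothesis of \cite{Schneider}, Conj.~2.5 says that $(\eta\chi^{-1})\circ\alpha^\vee$ is not of the form $t\mapsto t^m$ with $m\geq1$, for any positive root $\alpha$. For simple $\alpha$ this says exactly that $\alpha\notin I(\chi)$. So Cor.~\ref{cor-split} proves the conjecture. For general $F$ it proves the conjecture in the form which accounts for all embeddings of $F$. It also extends the criterion of \cite{AH2} from $n\leq3$ to all $n$.

(2) Let $G$ be split and let $\chi$ be smooth, with $\chi\circ\alpha^\vee\neq1$ for every simple root $\alpha$. Then every nonzero $G$-stable subspace of the smooth principal series is dense in $\Ind_B^G\chi$, however reducible the smooth principal series may be.

\end{document}
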